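# Hodge type and Frobenius slopes of singular fibres over a base of arbitrary dimension

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

All schemes are Noetherian and separated. For a proper scheme $Z$ over a field $k$, put

$$
\mathsf H^m(Z)=\begin{cases} \mathrm{gr}_F^0H^m_{\rm dR}(Z_{\bar k}) & \text{if char } k=0,\\ H^m(Z_{\bar k},W\mathcal O)\otimes\mathbb Q & \text{if char } k=p>0.\end{cases}
$$

In characteristic $p$ this is the part of rigid cohomology of slope $<1$. Over $\mathbb F_q$, the alternating trace of Frobenius on it computes $|Z(\mathbb F_q)|$ modulo $q$ [BBE].

### Known results

Let $f:X\to Y$ be a proper surjective morphism of smooth varieties. Esnault [E1] proved two theorems about its singular fibres.

* In characteristic $0$, if a smooth fibre has $H^i(\mathcal O)=0$ for all $i>0$, then every fibre has $\mathsf H^m=0$ for all $m>0$. She notes that her proof cannot separate the degrees.
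* Over $\mathbb F_q$, if the generic fibre has trivial $CH_0$ over a universal domain, then $q$ divides the Frobenius eigenvalues on every fibre in positive degrees. This refines a congruence of Fakhruddin and Rajan [FR].

The later results in mixed characteristic concern a **one-dimensional** base. Under a coniveau hypothesis, regular models have $1 \bmod q$ points [E2], and arbitrary models have a point [E3, EX]. The strongest result I know under a Hodge-theoretic hypothesis is due to Berthelot, Esnault and Rülling [BER, Theorem 1.3], and was reproved by Ertl [Er]:

> If $X$ is regular, proper and flat over a discrete valuation ring of mixed characteristic, with fraction field $K$ and perfect residue field $k$, and $H^m(X_K,\mathcal O)=0$, then $\mathsf H^m(X_k)=0$.

For semistable $X$, Wu [Wu] identifies $\mathsf H^m(X_k)$ with the slope $<1$ part of $D_{\rm cris}$. Over a finite field, Fakhruddin [Fa] obtains congruences modulo higher powers of $q$ from hypotheses on the Chow groups of all fibres.

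One cannot treat a larger base by restricting to a trait, because this destroys the regularity of $X$.

### New results

Call a scheme a *finite quotient* if it is normal and admits a finite surjection from a regular scheme. Regular schemes are examples.

**Setting.** The scheme $Y$ is integral with generic point $\eta$. It is of finite type over a field, or flat and of finite type over a discrete valuation ring of mixed characteristic with arbitrary residue field. The schemes $X_1,X_2$ are finite quotients with proper surjections $f_\nu:X_\nu\to Y$, and $g:X_1\to X_2$ is a surjective $Y$-morphism. All three morphisms send generic points to generic points. Finally, $y\in Y$ and $a=\dim\mathcal O_{Y,y}\ge1$.

**Theorem A.** *Suppose that $k(\eta)$ has characteristic $0$ and that*

$$
g^*:H^i(X_{2,\eta},\mathcal O)\to H^i(X_{1,\eta},\mathcal O)\quad\text{is surjective for } m-a<i\le m. \tag{$*_{m,a}$}
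$$

*Then $g^*:\mathsf H^m(X_{2,y})\to\mathsf H^m(X_{1,y})$ is bijective, whatever the characteristic of $k(y)$.*

Take $X_2=Y$ regular. In characteristic $0$ this contains Esnault's first theorem, and for $a=1$ it contains the theorem of [BER]. The main new case is mixed characteristic with $a\ge2$. The range of degrees is sharp: no positive $i$ can be omitted from it (Example 6.1).

There is a matching refinement of Esnault's second theorem. Throughout, $\ell\ne p$.

**Theorem B.** *Suppose that $Y$ is a variety over a finite field, the $X_\nu$ are smooth, and $y$ is closed. Suppose that $g^*:\mathsf H^i(X_{2,\eta})\to\mathsf H^i(X_{1,\eta})$ is surjective for $m-a<i\le m$. Then $g^*:H^m(X_{2,\bar y},\mathbb Q_\ell)\to H^m(X_{1,\bar y},\mathbb Q_\ell)$ is injective, and the Frobenius eigenvalues on its cokernel are divisible by $|k(y)|$ as algebraic integers.*

**Corollary C.** *Let $Y$ be regular, connected and of finite type over $\mathbb Z$ or $\mathbb Z_p$. Let $X\to Y$ be proper, with $H^0(X_\eta,\mathcal O)=k(\eta)$ and $H^i(X_\eta,\mathcal O)=0$ for $i>0$. Let $y\in Y(\mathbb F_q)$.*

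1. *If $X$ is regular and connected, then $|X_y(\mathbb F_q)|\equiv1 \pmod q$.*
2. *If $k(\eta)$ has characteristic $0$ and $X_\eta$ is smooth, then $X_y(\mathbb F_q)\neq\emptyset$, however singular $X$ is.*

The generic fibre alone does not control congruences modulo higher powers of $q$ [Fa, E4]. The last theorem shows that, modulo $q^\kappa$, one may ignore what happens in codimension $\ge\kappa$.

**Theorem D.** *Let $Y$ be any scheme of finite type over $\mathbb Z_p$, and $g:X_1\to X_2$ any morphism of regular proper $Y$-schemes. Let $Y^\circ\subset Y$ be an open subset such that the preimage of $Y\setminus Y^\circ$ has codimension $\ge\kappa$ in each $X_\nu$. Assume:*

1. *For every closed point $u$ of $Y^\circ_{\mathbb Q_p}$ and every $b<\kappa$, the map $g^*$ is bijective on $\mathrm{gr}^b_FH^*_{\rm dR}$ of the fibres over $u$.*
2. *For every closed point $u$ of $Y^\circ_{\mathbb F_p}$, the kernel and cokernel of $g^*$ on the $\ell$-adic cohomology of the fibres over $u$ have Frobenius eigenvalues divisible by $|k(u)|^\kappa$.*

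*Then $|X_{1,y}(\mathbb F_q)|\equiv|X_{2,y}(\mathbb F_q)|\pmod{q^\kappa}$ for every $y\in Y(\mathbb F_q)$.*

I do not prove a degree-by-degree $\ell$-adic statement in mixed characteristic.

**Method.** Theorem A is proved by induction on $a$, following the strategy of Deligne's finiteness theorem [De2]. The induction confines the problem to finitely many points, and a global theorem removes those points. The new tool that makes this work is a base change result for Witt vector cohomology (Proposition 3.2). The use of purity and of quotient singularities follows [E2, E3]. The use of $p$-adic Hodge theory follows [BER].

## 2. Birational invariance on fibres

### Alterations

We use de Jong's theorems in the following form ([dJ1], [dJ2, 5.13 and 5.15]). Let $X$ be integral, flat and of finite type over a field or an excellent discrete valuation ring. Let finitely many proper closed subsets of $X$ be given.

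There is a projective alteration $X'\to X$ with $X'$ regular, such that the preimages of these subsets are unions of components of one strict normal crossings divisor.

If $k(X)$ has characteristic $0$, we may also require the following. The field $k(X')$ contains a given finite extension of $k(X)$ and is Galois over $k(X)$. Its Galois group $G$ acts on $X'$. The divisor is *$G$-strict*: distinct components in one orbit are disjoint. In particular, $X'/G\to X$ is a proper birational morphism from a finite quotient.

### Motives

Let $DM(S)$ be the category of Beilinson motives over $S$, with unit object $\mathbb 1$. We use the following facts from [CD1, Chapter 14].

* **(M1)** The six operations exist, with proper base change, localization, and $h^!\simeq h^*(d)[2d]$ for $h$ smooth of relative dimension $d$.
* **(M2)** For a closed immersion $\iota$ of codimension $c$ between regular schemes, $\iota^!\mathbb 1\simeq\mathbb 1(-c)[-2c]$.
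* **(M3)** For $X$ regular and connected, $\mathrm{End}(\mathbb 1_X)=\mathbb Q$.
* **(M4)** Finite radicial surjections induce equivalences. If $X'$ is normal and $\pi:X'\to X'/G$ is a finite quotient map by a finite group, then $\mathbb 1=(\pi_*\mathbb 1)^G$.

We also use the rigid realization [CD2, DM, Tz].

* **(M5)** Over a perfect field of characteristic $p$, there is a cohomological functor from constructible motives to $F$-isocrystals. For $h:Z\to\operatorname{Spec}k$ proper, it sends $h_*\mathbb 1(-r)[m]$ to $H^m_{\rm rig}(Z)(-r)$, naturally in $Z$. In characteristic $0$, de Rham cohomology likewise gives a functor to vector spaces.

Let $\mathcal E(S)\subset DM(S)$ be the thick subcategory generated by the objects $h_*\mathbb 1(-r)$ with $h$ proper and $r\ge1$. These subcategories are stable under pullback and proper direct image. Over a perfect field of characteristic $p$, their objects have realizations of slope $\ge1$.

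**Lemma 2.1.** *Let $X$ be a finite quotient, flat and of finite type over a field or an excellent discrete valuation ring.*

1. *If $h:X'\to X$ is proper and surjective, then $\mathbb 1\to h_*\mathbb 1$ is a split monomorphism.*
2. *If $\iota:T\to X$ is closed and nowhere dense, then $\iota_*\iota^!\mathbb 1\in\mathcal E(X)$.*
3. *If $h:X'\to X$ is proper and birational and $X'$ is a finite quotient, then the cone of $\mathbb 1\to h_*\mathbb 1$ lies in $\mathcal E(X)$.*

*Proof.* We may assume $X$ is connected.

(1) Choose a finite surjection $X_0\to X$ with $X_0$ regular and connected. Its unit map splits, by (M4) applied to the normalization of $X$ in a normal closure of $k(X_0)$.

Choose a regular projective alteration $\pi:X''\to X_0$ such that $X''\to X$ factors through $X'$. It suffices to split $\mathbb 1\to\pi_*\mathbb 1$. Factoring $\pi$ through a projective bundle and using (M1) and (M2) gives $\pi^!\mathbb 1\simeq\mathbb 1$. By (M3), the composite
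$$\mathbb 1\to\pi_*\mathbb 1\simeq\pi_*\pi^!\mathbb 1\to\mathbb 1$$
is a rational number. Over a dense open set, $\pi$ is a composite of a finite radicial and a finite étale morphism. So this number is a nonzero multiple of the separable degree.

(2) Choose a regular alteration $\pi:X'\to X$ for which $\pi^{-1}T$ is a strict normal crossings divisor $\bigcup D_j$, with inclusion $\iota'$. By (1), $\iota_*\iota^!\mathbb 1$ is a summand of $\pi_*\iota'_*\iota'^!\mathbb 1$. By Mayer–Vietoris and (M2), the latter is an iterated extension of shifts of the direct images of $\mathbb 1_{D_I}(-|I|)$. Here $I\ne\emptyset$ and $D_I=\bigcap_{j\in I}D_j$.

(3) The cone is supported on a nowhere dense closed subset $\iota:T\to X$, so applying $\iota_*\iota^!$ does not change it. Now apply (2) to $X$ and to $X'$. ∎

Let $Y$ be as in the Setting, with $k(\eta)$ of characteristic $0$ and $k(y)$ of characteristic $p$. A *function algebra* is a finite product $L$ of finitely generated field extensions of $k(\eta)$. A *model* of $L$ is a finite quotient, proper over $Y$, with ring of rational functions $L$.

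By de Jong's theorem, models exist, any two are dominated by a third, and every homomorphism of function algebras comes from a morphism of models. By Lemma 2.1(3) and (M5),
$$\mathsf A^m(L):=\mathsf H^m(X_y)$$
is independent of the model $X$ and is a functor of $L$. It takes finite products to direct sums.

**Lemma 2.2.** *The functor $\mathsf A^m$ preserves injections. If $L'/L$ is a Galois étale algebra with group $G$, then $\mathsf A^m(L)=\mathsf A^m(L')^G$.*

*Proof.* The first claim follows from Lemma 2.1(1). For the second we may assume that $L$ and $L'$ are fields. Choose a Galois extension $L''/L$ containing $L'$, with a regular equivariant model $X''$. For each subgroup $H$ of its Galois group, $X''/H$ is a model of $L''^H$. By (M4), $\mathsf A^m(L''^H)=\mathsf A^m(L'')^H$. Apply this to the subgroups fixing $L$ and $L'$. ∎

## 3. Witt vector cohomology in families

In this section $g:X_1\to X_2$ is any morphism of proper schemes over an $\mathbb F_p$-scheme $S$. We write $F$ and $V$ for Frobenius and Verschiebung, so $FV=VF=p$. We write $[\,\cdot\,]$ for the Teichmüller lift and $x_0,x_1,\dots$ for the components of a Witt vector $x$. For an ideal $I$, the group $W(I)$ consists of the Witt vectors with all components in $I$. If $I$ is nilpotent, a power of $p$ kills $W(I)$.

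First let $S=\operatorname{Spec}A$. Choose a finite affine cover of $X_2$, and a finite affine cover of $X_1$ refining its preimage. Let $(C,\delta)$ be the cone of the induced map of Čech complexes of $\mathcal O$.

Each $C^i$ is a finite product of finitely generated $A$-algebras. The entries of $\delta$ are integral combinations of $A$-algebra homomorphisms. Hence the same formulas define complexes $W(C_{A'})$ and $W(sC_{A'})$, where $A'$ is an $A$-algebra, $C_{A'}=C\otimes_AA'$ and $s\in A$. Their differentials are $W(A')$-linear and commute with $F$ and $V$. They compute the cones of $g^*$ on the cohomology of $W\mathcal O$ and $W(s\mathcal O)$, since these sheaves are acyclic on affine schemes.

The approximation argument in the next lemma is modelled on the proof of [BBE, Theorem 2.4].

**Lemma 3.1.** *Let $A$ be a domain, let $E$ be the perfect closure of its fraction field, and fix $i$. There is a nonzero $s_0\in A$ such that, for every nonzero multiple $s$ of $s_0$ and every nonzero $b\in A$, the map*
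$$H^i\big(W(sC_{A[1/b]})\big)\otimes\mathbb Q\to H^i\big(W(C_E)\big)\otimes\mathbb Q$$
*is injective.*

*Proof.* Let $\mathcal T\subset H^i(W(C_E))$ be the set of classes killed by a power of $V$. It is a $W(E)$-submodule because $E$ is perfect. So its image $B$ in the finite-dimensional space $H^i(C_E)$ is an $E$-subspace.

*Step 1: generators.* Choose cocycles $w_1,\dots,w_d\in W(C^i_E)$ whose classes lie in $\mathcal T$ and map to a basis of $B$. For some $e$ we have
$$V^ew_j=\delta h_j\qquad(1\le j\le d).\tag{3.1}$$

Replace the components of $h_j$ of index $>e$ by zero. This does not change $\delta h_j$ modulo $V^{e+1}$. So (3.1) still holds for a new cocycle $w_j$ with the same zeroth component.

The $h_j$ now have finitely many nonzero components. They are therefore defined over the fraction field of the Noetherian ring $A'=A^{1/p^c}$, for some $c$. After multiplying them by the Teichmüller lift of a nonzero element of $A$, we can lift them to $W(C_{A'}^{i-1})$. The first $e$ components of $\delta h_j$ are then $A'$-torsion, and a second such multiplication kills them.

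Thus we may assume that (3.1) holds in $W(C_{A'})$ and that the classes of the $(w_j)_0$ span $B$. Applying $F^e$ gives $p^ew_j=\delta F^eh_j$.

Let $M\subset H^i(C_{A'})$ be the preimage of $B$. Its quotient by the span of the $(w_j)_0$ is a finitely generated torsion $A'$-module. Choose a nonzero $s_0\in A$ that kills this quotient and the $A'$-torsion ideal of the Noetherian ring $C^{i+1}_{A'}$.

These properties persist after inverting $b$ and after replacing $s_0$ by a multiple $s$. We therefore omit $b$ from the notation.

*Step 2: approximation.* Call $x\in W(s^4C^i_{A'})$ *admissible* if it is a cocycle whose class over $E$ lies in $\mathcal T$. We claim that every admissible $x$ can be written as
$$x=z+Vx',\qquad x'\text{ admissible},\quad p^ez\in\delta\, W(sC^{i-1}_{A'}).\tag{3.2}$$

Write $x_0=s^4u$. Then $\delta u$ is torsion, so $su$ is a cocycle, and its class lies in $M$. Hence
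$$s^2u=\sum_j\lambda_j(w_j)_0+\delta v$$
with $\lambda_j\in A'$ and $v\in C^{i-1}_{A'}$. Put
$$z=[s^2]\Big(\sum_j[\lambda_j]w_j+\delta[v]\Big).$$

Then $z_0=x_0$. For $n\ge1$, the component $z_n$ is divisible by $s^{2p^n}$, hence by $s^4$. So $z$ is admissible, and $x-z=Vx'$ with $x'$ admissible. Finally,
$$p^ez=\delta\Big([s^2]\Big(\sum_j[\lambda_j]F^eh_j+p^e[v]\Big)\Big).$$
This proves (3.2).

Iterating (3.2) and summing $V$-adically, we find that $p^ex\in\delta\, W(sC^{i-1}_{A'})$ for every admissible $x$.

*Step 3: conclusion.* Let $x\in W(sC^i)$ be a cocycle whose class over $E$ is torsion. For large $N$, the image of $p^Nx=V^NF^Nx$ in $W(C^i_{A'})$ is admissible. So $p^{N+e}x$ is a coboundary in $W(sC_{A'})$.

The maps $C^n_{A'}\to C^n$ given by $u\otimes\lambda\mapsto u^{p^c}\lambda^{p^c}$ induce a map of complexes $W(sC_{A'})\to W(sC)$. Its composite with $W(sC)\to W(sC_{A'})$ is $F^c$. Applying this map and then $V^c$ shows that $p^{N+e+c}x$ is a coboundary in $W(sC)$. ∎

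Now let $S$ be arbitrary. For a closed subscheme $Z\subset S$, let $\mathcal H^i_Z$ be the $i$-th cohomology sheaf, on $S$, of
$$\mathcal K_Z=\operatorname{Cone}\big(Rf_{2*}W\mathcal O_{X_2\times_SZ}\to Rf_{1*}W\mathcal O_{X_1\times_SZ}\big)\otimes\mathbb Q.$$
It depends only on $Z_{\rm red}$.

For $\tau\in S$, let $\mathsf H^i(g_\tau)$ be the cohomology of the corresponding cone for the geometric fibres over $\tau$. Its vanishing can be tested over the perfect closure of $k(\tau)$, since rigid cohomology commutes with extension of perfect fields.

**Proposition 3.2.**

1. *The map $\mathcal H^i_S\to\mathcal H^i_Z$ is surjective for every closed $Z\subset S$.*
2. *The sheaf $\mathcal H^i_S$ is supported on the closure of a finite set of points $\tau$ with $\mathsf H^i(g_\tau)\ne0$.*

*Proof.* We may assume $S=\operatorname{Spec}A_0$ is affine and reduced. Let $\tau$ be a generic point outside $Z$, with prime ideal $\mathfrak p$, and put $A=A_0/\mathfrak p$.

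Choose $s\in A_0\setminus\mathfrak p$ vanishing on $Z$ and on the other components of $S$. Multiplying it by a further element, we may assume that Lemma 3.1 applies to its image in $A$ in degrees $i$ and $i+1$. Let $S'\subsetneq S$ be the zero scheme of $s$. There is an exact sequence
$$\mathcal R^i\to\mathcal H^i_S\to\mathcal H^i_{S'}\to\mathcal R^{i+1},$$
where $\mathcal R^n$ is defined like $\mathcal H^n_S$, with $W(s\mathcal O)$ in place of $W\mathcal O$.

Since $s\mathfrak p=0$, the ideal $s\mathcal O_{X_\nu}\cap\mathfrak p\mathcal O_{X_\nu}$ has square zero. So $\mathcal R^n$ can be computed after base change to $A$. By Lemma 3.1, for $n=i,i+1$ it embeds in a constant sheaf on $\operatorname{Spec}A$, and this constant sheaf is zero if $\mathsf H^n(g_\tau)=0$.

In particular, $\mathcal R^{i+1}$ has no nonzero local section supported in $S'$. Therefore $\mathcal H^i_S\to\mathcal H^i_{S'}$ is surjective, and it is bijective if $\mathsf H^i(g_\tau)=0$.

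Part (1) follows by Noetherian induction. For (2), there is nothing to prove if $\mathsf H^i(g_\tau)\ne0$ at every generic point of $S$. Otherwise choose a generic point where it vanishes, take $Z=\emptyset$, and replace $S$ by $S'$. ∎

## 4. Characteristic zero

**Proposition 4.1.** *In the Setting, let $Y$ be a variety of dimension $n$ over a field of characteristic $0$.*

1. *If $Y$ is proper and $(*_{m,n+1})$ holds, then $H^m(X_2,\mathcal O)\to H^m(X_1,\mathcal O)$ is bijective.*
2. *Theorem A holds for $Y$.*

*Proof.* In (2), lift a transcendence basis of $k(y)$ to $\mathcal O_{Y,y}$ and adjoin it to the ground field. This makes $y$ closed, with $n=a$.

Finite quotients in characteristic $0$ have rational singularities [KM, 5.13]. So we may compute $Rf_{\nu*}\mathcal O$ on compatible resolutions $\tilde X_\nu$. Restricting to a resolved multisection of $\tilde X_1\to\tilde X_2$ and taking the trace gives a splitting
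$$Rf_{1*}\mathcal O=Rf_{2*}\mathcal O\oplus Q.$$

The Grothendieck dual $\mathbb DQ$ is a summand of the direct image of the dualizing complex of $\tilde X_1$. By Kollár's theorem [Ko, 2.1], the sheaves $\mathcal F_i=\mathcal H^{-n-i}(\mathbb DQ)$ are torsion-free. The generic stalk of $\mathcal F_i$ is dual to $H^i(Q_\eta)$. So $\mathcal F_i=0$ for every $i$ covered by the hypothesis.

(1) The dual of $H^m(Y,Q)$ is $H^{-m}(Y,\mathbb DQ)$. It is filtered by subquotients of the groups $H^{n+i-m}(Y,\mathcal F_i)$. Such a group vanishes unless $m-n\le i\le m$, and in that range $\mathcal F_i=0$.

(2) The Matlis dual of $\mathcal H^m(Q)_y$ is $H^{-m}_y(\mathbb DQ)$. It is filtered by subquotients of the groups $H_y^{n+i-m}(\mathcal F_i)$. As $\mathcal F_i$ is torsion-free, such a group vanishes unless $m-n<i\le m$, and in that range $\mathcal F_i=0$. Thus $g^*$ is bijective on the stalks $(R^mf_{\nu*}\mathcal O)_y$.

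Next, the natural map $(R^mf_{1*}\mathcal O)_y\otimes\overline{k(y)}\to\mathsf H^m(X_{1,y})$ is surjective. This can be checked over $\mathbb C$. There the surjection $H^m(X_{1,y},\mathbb C)\to\mathrm{gr}^0_F$ factors as
$$(R^mf^{\rm an}_{1*}\mathbb C)_y\to(R^mf^{\rm an}_{1*}\mathcal O)_y\to H^m(X_{1,y},\mathcal O)\to \mathrm{gr}^0_F,$$
and we conclude by GAGA.

Hence $g^*$ is surjective on $\mathsf H^m$ of the fibres. It is injective by Lemma 2.1(1) and strictness of the Hodge filtration. ∎

## 5. A complete discrete valuation ring

Let $R$ be a complete discrete valuation ring of mixed characteristic, with fraction field $K$ and algebraically closed residue field $k$. We use two results of $p$-adic Hodge theory.

**(P1)** For a variety $P$ over $K$, or over a finite extension of $\mathbb Q_p$, the representation $H^m(P_{\bar K},\mathbb Q_p)$ is potentially semistable. Its $D_{\rm dR}$ is naturally $H^m_{\rm dR}(P)$ with the Hodge filtration [Ts, Be].

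**(P2)** Let $X$ be projective and strictly semistable over $\mathcal O_M$, where $M/K$ is finite, with geometrically connected generic fibre. There are isomorphisms
$$\mathsf H^m(X_k)\simeq H^m_{\rm HK}(X)^{<1}\simeq D_{{\rm st},M}\big(H^m(X\otimes_{\mathcal O_M}\bar M,\mathbb Q_p)\big)^{<1}.$$
They are natural for $R$-morphisms between such schemes, with $M$ allowed to vary.

The first isomorphism is induced by the projection from the logarithmic de Rham–Witt complex to $W\mathcal O$; see [BER, proof of Theorem 2.1]. The second is the semistable comparison theorem, together with its compatibility with extension of the base field [Ts, Be]. The monodromy operator lowers slopes by one, so it vanishes on these spaces, and no choice of uniformizer enters.

**Proposition 5.1.** *In the Setting, let $Y=\operatorname{Spec}R$. If $H^m(X_{2,K},\mathcal O)\to H^m(X_{1,K},\mathcal O)$ is bijective, then so is $\mathsf H^m(X_{2,k})\to\mathsf H^m(X_{1,k})$.*

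*Proof.* If a potentially semistable representation has all Hodge filtration jumps $\ge\kappa$, then its $D_{\rm pst}$ has slopes $\ge\kappa$. This follows from weak admissibility, applied to the part of smallest slope.

Both $D_{\rm st}$ and $\mathrm{gr}^0D_{\rm dR}$ are exact on potentially semistable representations. Applying the previous remark to kernels and cokernels gives:

(†) A morphism of potentially semistable representations with jumps $\ge0$ that is bijective on $\mathrm{gr}^0D_{\rm dR}$ is bijective on $D_{\rm st}^{<1}$.

For a function algebra $L$ over $K$, choose a smooth proper $K$-scheme $P$ with ring of rational functions $L$, and put
$$\mathsf B^m(L)=D_{{\rm st},K}\big(H^m(P\otimes_K\bar K,\mathbb Q_p)\big)^{<1}.$$

The group $H^m(P,\mathcal O)$ is a birational invariant. It satisfies Galois descent in $L$, because quotient singularities are rational. By (P1) and (†), $\mathsf B^m$ is therefore a well-defined functor satisfying Galois descent. It preserves injections, since a surjection of smooth proper schemes is injective on cohomology. So $\mathsf B^m$ has the properties listed in Lemma 2.2.

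Let $L_\nu$ be the function algebra of $X_\nu$. By hypothesis and (†), $\mathsf B^m(L_2)\to\mathsf B^m(L_1)$ is bijective. It remains to identify this map with $\mathsf A^m(L_2)\to\mathsf A^m(L_1)$.

For the function field $L'$ of a scheme $X'$ as in (P2), Shapiro's lemma and (P2) give an isomorphism $c_{X'}:\mathsf A^m(L')\to\mathsf B^m(L')$, natural in $X'$.

Now let $L$ be any function field. By [dJ1, 6.5] there is such an $X'$ with $L'/L$ finite. Apply the same theorem to the closure of a graph in a product of copies of $X'$. This gives another such scheme $X''$, whose function field $L''$ contains a Galois closure of $L'/L$, such that every $L$-embedding $\sigma:L'\to L''$ comes from a morphism $X''\to X'$.

For both $\Phi=\mathsf A^m$ and $\Phi=\mathsf B^m$, injectivity and Galois descent give
$$\Phi(L)=\{\xi\in\Phi(L'):\ \Phi(\sigma)\xi\in\Phi(L'')\text{ is independent of }\sigma\}.$$
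So $c_{X'}$ restricts to an isomorphism $\mathsf A^m(L)\simeq\mathsf B^m(L)$.

Choose $X'$ first for each factor of $L_2$. Then choose it for each factor of $L_1$ so that it maps to the corresponding choice for $L_2$. By naturality, the resulting isomorphisms commute with $g^*$. ∎

## 6. Proof of Theorem A

By Proposition 4.1(2), we may assume that $Y$ lies over a discrete valuation ring $R$ of mixed characteristic, with fraction field $K$ and residue field $k$, and that $y\in Y_k$.

By Lemma 2.2, $g^*$ is injective on $\mathsf H^i$ of the fibres over every $\tau\in Y_k$, for every $i$. Its cokernel is therefore $\mathsf H^i(g_\tau)$. We show that $\mathsf H^m(g_y)=0$ by induction on $a$, for all $R$, $Y$, $g$ and $m$ simultaneously.

**Step 1: we may assume that $y$ is closed in $Y_k$ and $\dim Y_K=a-1$.**

Shrink $Y$, and lift a transcendence basis of $k(y)/k$ to functions $x_1,\dots,x_t$. Let $\varpi$ be a uniformizer of $R$. Replace $R$ by $R_1=R[x_1,\dots,x_t]_{(\varpi)}$ and $Y$ by its localization $Y\otimes_{R[x]}R_1$. The dimension formula gives the claim.

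**Step 2: we may assume that $R$ is complete and $k$ is algebraically closed.**

A base change may make $Y$ reducible. In that case the normal schemes $X_\nu$ split according to the component of $Y$ they dominate, and we treat the components separately. The hypothesis $(*_{m,a})$ is preserved by field extensions and by changes of model.

Strict henselization and completion of $R$ are regular morphisms, since $R$ is excellent. So they preserve finite quotients. It therefore suffices to pass from a strictly henselian $R$ to a ring with perfect residue field. This can destroy regularity and needs an argument.

Adjoin to $R$ compatible $p$-power roots of lifts of a $p$-basis of $k$. The result is a discrete valuation ring $R_\infty$ with uniformizer $\varpi$ and residue field $\bar k$. It is a filtered union of discrete valuation rings $R_\lambda$ finite over $R$, with fraction fields $K_\lambda$.

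Choose compatible proper birational morphisms $\tilde X_\nu\to X_\nu\otimes R_\infty$ from finite quotients. These schemes, their finite regular covers and the morphisms between them descend to some $R_\lambda$. Normality and regularity descend along faithfully flat maps. So the descended schemes are models, over $Y$, of $L_\nu\otimes_KK_\lambda$, where $L_\nu$ is the function algebra of $X_\nu$.

The residue extension of $R_\lambda/R$ is radicial. Hence the geometric fibres of these models over $y$ agree, up to nilpotents, with those of $\tilde X_\nu$ over the point above $y$. The theorem over $R_\infty$ thus says that
$$\mathsf A^m(L_2\otimes K_\lambda)\to\mathsf A^m(L_1\otimes K_\lambda)$$
is surjective.

Let $K'$ be a Galois closure of $K_\lambda/K$. By Lemma 2.2 and exactness of invariants, the cokernel for $K$ injects into the cokernel for $K'$. This injection factors through the cokernel for $K_\lambda$, which is zero. So the theorem over $R_\infty$ implies the theorem over $R$.

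**Step 3: global vanishing.**

Replace $Y$ by a projective closure over $R$ of an affine neighbourhood of $y$. Choose models of $L_2\to L_1$ over it. By §2 this does not change $\mathsf H^m(g_y)$.

Since $\dim Y_K=a-1$, Proposition 4.1(1) shows that $g^*$ is bijective on $H^m(X_{\nu,K},\mathcal O)$. Apply Proposition 5.1 and Lemma 2.2 to the $X_\nu$, viewed as schemes over $R$. In the notation of §3, with $S=Y_k$, we obtain
$$H^m(S,\mathcal K_S)=0.\tag{6.1}$$

**Step 4: from global to local.**

Let $\tau\in S$ have closure of dimension $t\ge1$. Then $1\le\dim\mathcal O_{Y,\tau}=a-t<a$. (There is no such $\tau$ when $a=1$.) For $0\le b\le t$, the condition $(*_{m,a})$ implies $(*_{m-b,\,a-t})$. By induction, $\mathsf H^{m-b}(g_\tau)=0$.

By Proposition 3.2(2), the sheaf $\mathcal H^m_S$ is therefore supported at finitely many closed points. For $b\ge1$, the sheaf $\mathcal H^{m-b}_S$ is supported on a closed set of dimension $\le b-1$.

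In the hypercohomology spectral sequence of $\mathcal K_S$, the differentials leaving $H^0(S,\mathcal H^m_S)$ land in subquotients of $H^{b+1}(S,\mathcal H^{m-b}_S)$, for $b\ge1$. These groups vanish for dimension reasons. So $H^0(S,\mathcal H^m_S)$ is a quotient of $H^m(S,\mathcal K_S)$, and it is zero by (6.1).

As $\mathcal H^m_S$ has finite support, it is zero. Proposition 3.2(1), with $Z=\{y\}$, now gives $\mathsf H^m(g_y)=0$. ∎

**Example 6.1 (sharpness).** Let $Y$ be regular and $k(y)$ infinite. Fix $i\ge1$ with $m-a<i\le m$, and put $b=m-i$. After shrinking $Y$, let $\tilde Y\subset Y\times\mathbb P^b$ be the blow-up of the ideal generated by $b+1$ members of a regular system of parameters at $y$.

Let $Z\subset\mathbb P^b\times\mathbb P^{i+1}$ be a general hypersurface of bidegree $(b+1,i+2)$ over $k(y)$. It is a smooth Calabi–Yau variety of dimension $m$. In characteristic $p$ its Hasse invariant is nonzero, because this is an open condition satisfied by the product of the coordinates. So $\mathsf H^m(Z)\ne0$.

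Lift the equation of $Z$ to define $X\subset\tilde Y\times\mathbb P^{i+1}$. Then $X_y=Z$, and $X$ is regular along $Z$. After shrinking $Y$, it is regular everywhere.

The generic fibre is a hypersurface of degree $i+2$ in $\mathbb P^{i+1}$. Thus $X\to Y$ satisfies the surjectivity hypothesis in every degree except $i$, and the conclusion fails in degree $m$.

## 7. Proofs of Theorem B and Corollary C

Write $\bar{\mathbb Z}$ for the ring of algebraic integers. An $\ell$-adic complex on a scheme of finite type over $\mathbb F_p$ has *level $\ge\kappa$* if, at every closed point $u$, the Frobenius eigenvalues on its stalks lie in $|k(u)|^\kappa\bar{\mathbb Z}$. We use three standard facts.

**(L1) Integrality** [De1, Zh]. The functors $Rf_!$ and $Rf_*$ preserve level $\ge\kappa$. If a sheaf $\mathcal F$ on $Z$ has level $\ge0$, then $H^b_c(\bar Z,\mathcal F)$ has level $\ge b-\dim Z$.

**(L2) Purity** [Fu1]. Let $\iota:T\to X$ be closed of codimension $\ge\kappa$, with $X$ regular and of finite type over $\mathbb Z_p$. Stratify $T$ by connected regular subschemes $\iota_\alpha:T_\alpha\to X$. Then $\iota_*R\iota^!\mathbb Q_\ell$ is an iterated extension of the complexes $R\iota_{\alpha*}\mathbb Q_\ell(-c_\alpha)[-2c_\alpha]$, with $c_\alpha\ge\kappa$.

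Moreover, let $j$ be the inclusion of the complement of a strict normal crossings divisor. At a point on $r$ branches, $R^bj_*\mathbb Q_\ell$ has stalk $\bigwedge^b(\mathbb Q_\ell(-1)^r)$.

**(L3) Unipotence.** At such a point, with residue field $\mathbb F_q$, let $\mathcal L$ be a lisse sheaf on the complement of the divisor. Suppose that it has a lattice which is trivial modulo $\ell^2$ over the strict henselization. Then, over the henselization, $\mathcal L$ has a filtration whose graded pieces $\mathcal G_0,\mathcal G_1,\dots$ extend to lisse sheaves. On stalks, $\mathcal G_0=j_*\mathcal L$ and $\mathcal G_{n+1}\subset\mathcal G_n(-1)^r$.

Indeed, the geometric local monodromy is pro-$\ell$, so it factors through $\mathbb Z_\ell(1)^r$ by Abhyankar's lemma. Each element is conjugate to its $q$-th power, so its eigenvalues are roots of unity. They are congruent to $1$ modulo $\ell^2$, hence equal to $1$. Take the filtration by successive invariants; the logarithms of monodromy give the inclusions.

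### Proof of Theorem B

The argument of Lemma 2.1(1) also splits $\mathbb Q_\ell\to Rh_*\mathbb Q_\ell$ for every proper surjection $h$ onto a smooth variety. This gives the injectivity.

Put $\mathcal C=\operatorname{Cone}(Rf_{2*}\mathbb Q_\ell\to Rf_{1*}\mathbb Q_\ell)$. Its stalks are the cokernels in question. Choose a smooth dense open $j:U\to Y$ on which the sheaves $\mathcal L^i=\mathcal H^i(\mathcal C)$ are lisse. They have level $\ge0$.

*Claim 1. After shrinking $U$, the sheaf $\mathcal L^i$ has level $\ge1$ for $m-a<i\le m$.*

By Lemma 2.1(1) and the hypothesis, $\mathsf H^i(g_\eta)=0$. By Proposition 3.2 we may assume that $\mathsf H^i(g_u)=0$ for all closed $u\in U$. So the cokernel of $g^*$ on $H^i_{\rm rig}$ of the fibres over $u$ has slopes $\ge1$.

Choose an alteration of $X_{\nu,\eta}$ that is smooth and projective over a finite extension of $k(\eta)$, and spread it out over $U$. By the splitting, the $\ell$-adic and rigid cohomology of $X_{\nu,u}$ embed in those of a smooth projective scheme. So both are pure, of weight equal to the degree.

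Their characteristic polynomials can therefore be read off from the zeta function. Hence they agree and have integer coefficients. The same holds for the cokernels of $g^*$, which proves the claim.

*Claim 2. If $\mathcal L$ is lisse on $U$ of level $\ge0$, then $(R^bj_*\mathcal L)_{\bar y}$ has level $\ge1$ for $b\ge a$.*

Choose a regular alteration $\pi:Y'\to Y$ such that $j':\pi^{-1}U\to Y'$ is the complement of a strict normal crossings divisor and (L3) applies to $\pi^*\mathcal L$. By (L1), the graded pieces in (L3) have level $\ge0$. By (L2), $R^ej'_*\pi^*\mathcal L$ then has level $\ge e$.

The stalk in question is a summand of $H^b(\pi^{-1}(\bar y),Rj'_*\pi^*\mathcal L)$. By (L1), the contributions with $e\ge1$ have level $\ge1$. So does the contribution with $e=0$, because $\dim\pi^{-1}(y)\le a-1$. This proves the claim.

By (L1) and (L2), the cone of $\mathcal C\to Rj_*j^*\mathcal C$ has level $\ge1$. So it suffices to treat the stalks $(R^{m-i}j_*\mathcal L^i)_{\bar y}$ for $i\le m$. For $i>m-a$, use Claim 1 and (L1). For $i\le m-a$, use Claim 2. ∎

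### Proof of Corollary C

Take $X_1=X$ and $X_2=Y$.

Suppose $k(\eta)$ has characteristic $0$. Then (1) follows from Theorem A and the trace formula of [BBE], even when $X$ is only a connected finite quotient. For (2), apply this to a finite quotient mapping properly and birationally onto the closure of $X_\eta$. Its fibre over $y$ has an $\mathbb F_q$-point, and so does $X_y$.

Suppose $k(\eta)$ has characteristic $p$. The hypothesis gives $R\Gamma(X_{\bar\eta},W_n\mathcal O)=W_n(k(\bar\eta))$ by induction on $n$. So Theorem B applies in all degrees, and (1) follows from the Grothendieck trace formula. ∎

## 8. Proof of Theorem D

Let $T$ be of finite type over $\mathbb Z_p$. Call $\mathcal F\in D^b_c(T,\mathbb Q_\ell)$ *$\kappa$-divisible* if both of the following hold.

* Its restriction to $T_{\mathbb F_p}$ has level $\ge\kappa$.
* Let $M/\mathbb Q_p$ be finite with residue field $\mathbb F_q$, let $u\in T(M)$, and let $\phi\in\mathrm{Gal}(\bar M/M)$ lift the geometric Frobenius. Then the alternating trace $\operatorname{tr}(\phi\mid\mathcal F_{\bar u})$ lies in $q^\kappa\bar{\mathbb Z}$.

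We use the following results of Ochiai [Oc], for $Z$ proper over $M$. The eigenvalues of $\phi$ on $H^*(Z_{\bar M},\mathbb Q_\ell)$ are algebraic integers. The alternating trace is a rational integer. It equals the alternating trace on the Weil–Deligne representation attached to $D_{\rm pst}H^*(Z_{\bar M},\mathbb Q_p)$. The last statement is proved there for smooth $Z$, and it extends to all proper $Z$ by additivity and resolution of singularities.

The next proof uses the twisting technique from Gabber's work on independence of $\ell$ [Fu2].

**Proposition 8.1.** *Let $v:T\to Y$ be an immersion of schemes of finite type over $\mathbb Z_p$, and let $\mathcal F$ be $\kappa$-divisible on $T$. Then*
$$\operatorname{tr}\big(\mathrm{Frob}\mid(Rv_*\mathcal F)_{\bar y}\big)\in q^\kappa\bar{\mathbb Z}$$
*for every $q$ and every $y\in Y(\mathbb F_q)$.*

*Proof.* The conclusion is additive in $\mathcal F$. By (L1), it holds for complexes supported on $T_{\mathbb F_p}$. So we may assume $\mathcal F=w_!\mathcal G$, where $w:U\to T$ is an immersion of a $\mathbb Q_p$-scheme and $\mathcal G$ is $\kappa$-divisible.

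We use induction on $\dim U$. We may assume that $U$ is smooth and irreducible and that $\mathcal G$ has lisse cohomology sheaves. Replacing $Y$ by the closure of $U$, we may assume that $U\subset T\subset Y$ are dense open subsets.

*Reduction to normal crossings.* Choose a regular Galois alteration $\pi:Y'\to Y$ with group $G$ such that:

* the complements of $U'=\pi^{-1}U$ and $T'=\pi^{-1}T$ are $G$-strict normal crossings divisors;
* the cohomology sheaves of $\pi^*\mathcal G$ have lattices that are trivial modulo $\ell^2$.

On $U$, let $\mathcal N$ be the cone of $\mathbb Q_\ell\to(R\pi_*\mathbb Q_\ell)^G$. It is supported in smaller dimension, and Frobenius lifts have integral eigenvalues on its stalks. So $\mathcal G\otimes\mathcal N$ is $\kappa$-divisible and is covered by the induction.

It remains to treat $(R\pi_*\mathcal P)^G$, where $\mathcal P=Rv'_*w'_!\pi^*\mathcal G$ and $w':U'\to T'$, $v':T'\to Y'$ are the inclusions.

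*Twisting.* The trace at $y$ is
$$t(y)=\frac1{|G|}\sum_{\gamma\in G}\operatorname{tr}\big(\gamma\,\mathrm{Frob}\mid R\Gamma(Y'_{\bar y},\mathcal P)\big).$$
Let $Y'_\gamma$ be the unramified twist of $Y'\otimes_{\mathbb Z_p}W(\mathbb F_q)$ on which Frobenius acts as $\gamma\,\mathrm{Frob}$. It is regular and maps to $Y$. Its boundary divisor has strict normal crossings, by $G$-strictness.

By the trace formula, the term indexed by $\gamma$ is a sum of local traces of the twisted complex $\mathcal P$ at points $y'\in Y'_\gamma(\mathbb F_q)$.

*The local trace.* By (L3), the local trace at $y'$ equals
$$\theta\cdot\operatorname{tr}\big(\mathrm{Frob}\mid(Rv'_*w'_!\mathbb Q_\ell)_{\bar y'}\big).$$
Here $\theta$ is the alternating sum of the Frobenius traces at $y'$ on the extended graded pieces of the cohomology sheaves of $\pi^*\mathcal G$.

The second factor is an integer. To see this, resolve $w'_!\mathbb Q_\ell$ by constant sheaves on intersections of boundary components and use (L2).

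Choose regular parameters $t_1,\dots,t_d$ at $y'$ that include equations of the boundary branches. The equations $t_1=\dots=t_d$ define a trait through $y'$ with residue field $\mathbb F_q$. Its generic point lies outside the boundary, hence in characteristic $0$.

Completing this trait gives a point $u\in U(M)$, where $M$ has residue field $\mathbb F_q$. Then $\theta=\operatorname{tr}(\phi\mid\mathcal G_{\bar u})$, which lies in $q^\kappa\bar{\mathbb Z}$. Thus $|G|\,t(y)\in q^\kappa\bar{\mathbb Z}$.

*Removing the denominator.* The same holds over every $\mathbb F_{q^n}$. Write the trace over $\mathbb F_{q^n}$ as $q^{\kappa n}\sum_jn_j\beta_j^n$, with distinct nonzero $\beta_j$ and nonzero integers $n_j$. Then
$$|G|\sum_j n_j\beta_j^n\in\bar{\mathbb Z}\qquad\text{for all }n\ge1.$$

The generating series is rational with algebraic coefficients, so the $\beta_j$ are algebraic. Inverting a Vandermonde matrix shows that the powers of each $\beta_j$ have bounded denominators. So $\beta_j\in\bar{\mathbb Z}$, and $t(y)\in q^\kappa\bar{\mathbb Z}$. ∎

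*Proof of Theorem D.* Put $\mathcal C=\operatorname{Cone}(Rf_{2*}\mathbb Q_\ell\to Rf_{1*}\mathbb Q_\ell)$. Its trace at $y$ is $|X_{1,y}(\mathbb F_q)|-|X_{2,y}(\mathbb F_q)|$. Let $v:Y^\circ\to Y$ be the inclusion.

We first check that $v^*\mathcal C$ is $\kappa$-divisible. In characteristic $p$ this is hypothesis (2).

At $u\in Y^\circ(M)$, Ochiai's theorem shows that the trace is an integer. It can be computed on $D_{\rm pst}$ of the kernels and cokernels of $g_u^*$ on $p$-adic étale cohomology. By hypothesis (1) and (P1), these representations have Hodge filtration jumps $\ge\kappa$. Hence they have slopes $\ge\kappa$, as in §5, and the trace has the required divisibility.

By Proposition 8.1, the trace of $Rv_*v^*\mathcal C$ at $y$ lies in $q^\kappa\bar{\mathbb Z}$.

This trace differs from that of $\mathcal C$ by the traces of the complexes $Rf_{\nu*}\iota_{\nu*}R\iota_\nu^!\mathbb Q_\ell$, where $\iota_\nu$ is the inclusion of the preimage of $Y\setminus Y^\circ$. By (L2) and Proposition 8.1, the local traces of $\iota_{\nu*}R\iota_\nu^!\mathbb Q_\ell$ at $\mathbb F_q$-points lie in $q^\kappa\bar{\mathbb Z}$. The trace formula for $f_\nu$ completes the proof. ∎

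Taking $\kappa=1$ and $Y^\circ$ a small open subset of $Y_{\mathbb Q_p}$ gives a second proof of Corollary C(1) in mixed characteristic. It uses neither motives nor Witt vector cohomology.
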